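# Almost r-embeddings below the metastable dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of mapping a simplicial complex to $\mathbb R^d$ so that no $r$ pairwise disjoint faces have a common image point. Such maps are called *almost $r$-embeddings*. When $r$ is not a prime power, Avvakumov, Karasev and A. Skopenkov constructed them for all $k$-complexes in the *metastable* range $rd\ge (r+1)k+3$. We go below this range and find the exact threshold for all large $k$:

**Theorem.** *Let $q$ be the least prime power with $q\ge r$, and let $k\ge 2rq^2$. Every $k$-complex has an almost $r$-embedding in $\mathbb R^d$ if and only if $(q-1)d\ge qk+q-r+1$.*

We also show that, for $r$ not a prime power, a topological Tverberg theorem in $\mathbb R^d$ needs a simplex of dimension at least $r(d-3\sqrt d)$. This is asymptotically sharp whenever $r+1$ is a prime power, for instance for $r=6$. The proofs use *$\beta$-invariants* of the multiple point sets of a map, and need no Whitney trick.

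## 1. Introduction

A map $f:K\to\mathbb R^d$ of a finite simplicial complex is an *almost $r$-embedding* if $f\sigma_1\cap\dots\cap f\sigma_r=\emptyset$ for any pairwise disjoint faces $\sigma_1,\dots,\sigma_r$. All maps are continuous, $r\ge2$, and a *$k$-complex* is a finite complex of dimension at most $k$. We study two classical questions.

- *The van Kampen–Flores problem.* For which $d$ does every $k$-complex have an almost $r$-embedding in $\mathbb R^d$?
- *The topological Tverberg problem.* What is the least $N=N_r(d)$ such that the simplex $\Delta^N$ has no almost $r$-embedding in $\mathbb R^d$?

What is known depends on the arithmetic of $r$.

**Prime powers.** In this case both problems are solved: general position is optimal.

**Theorem 1.1.** *Let $q$ be a prime power, $d\ge1$, and $f:\Delta^N\to\mathbb R^d$ a map.*

(a) [BSS81, Oz87, Vo96] *If $N\ge(q-1)(d+1)$, then the images of some $q$ pairwise disjoint faces have a common point.*

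(b) [JVZ17] *Suppose $N\ge(q-1)(d+2)$, $k\ge0$, $0\le s<q$ and $qk+s\ge(q-1)d$. Then these faces can be chosen so that $s$ of them have dimension at most $k+1$ and the other $q-s$ have dimension at most $k$.*

The case $s=0$ of (b) is the generalized van Kampen–Flores theorem of Sarkaria and Volovikov.

**Other multiplicities.** Let $r$ not be a prime power. Using Özaydin's theorem [Oz87] and an $r$-fold Whitney trick, Mabillard and Wagner [MW15] showed that general position is no longer optimal for $k$-complexes. Together with the constraint method [Gr10, BFZ14], this gave counterexamples to the topological Tverberg conjecture [Fr15, BFZ19]; see also [AMSW21].

The strongest earlier results known to us are those of [AKS23]. Every $k$-complex has an almost $r$-embedding in $\mathbb R^d$ for $rd\ge(r+1)k+3$, and
$$N_r(d)\ge r(d+1)-r\left\lceil\frac{d+2}{r+1}\right\rceil-1=\Bigl(r-1+\frac1{r+1}\Bigr)d+O(1).$$
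Both are limited by the metastable range, in which the $r$-fold Whitney trick works [MW16, Sk17].

Blagojević, Frick and Ziegler conjectured that $N_r(d)=r(d+1)-1$ for $d>r$ [BFZ19, Conjecture 5.5]. The conjectured upper bound was announced in the preprint [FS20], which we do not use.

**Below the metastable range.** Our first result solves the van Kampen–Flores problem for every $r$ and all large $k$.

**Theorem 1.2.** *Let $q$ be the least prime power with $q\ge r$, and let $k\ge 2rq^2$. Every $k$-complex has an almost $r$-embedding in $\mathbb R^d$ if and only if*
$$(q-1)d\ge qk+q-r+1 .$$

The "only if" part follows at once from Theorem 1.1(b), so the content is that there are no other obstructions. Our second result gives the conjectured lower bound for $N_r(d)$ up to a term of lower order.

**Theorem 1.3.** *If $r$ is not a prime power, then $N_r(d)\ge r(d-3\sqrt d)$ for all $d\ge1$. If in addition $r+1$ is a prime power, then*
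$$\lim_{d\to\infty}N_r(d)/d=r .$$

The second assertion applies to $r=6,10,12,15,18,22,24,\dots$ We do not determine $N_r(d)$ exactly.

**Example.** The least $d$ such that every $15000$-complex has an almost $14$-embedding in $\mathbb R^d$ is $16001$. The bound of [AKS23] is $16072$. By Theorem 6.1 below, $5639\le N_6(1000)\le 6005$. The lower bound of [AKS23] is $5141$.

Our plan has a parallel in the work of Cencelj, Repovš and M. Skopenkov on knotted tori below the metastable dimension [CRS12], which builds on [Ko88, HK98]. They admit self-intersections of a controlled kind. They then obtain a complete obstruction to removing them from the double point manifold, its double covering, and the classifying map of that covering. We consider similar coverings for all multiplicities at once.

**Organization of the paper.** §2 states the lifting theorem on which both results rest. §3 defines and estimates the $\beta$-invariants, and §4 proves the lifting theorem. §5 refines it so that no dimensions are lost. §6 deduces Theorems 1.2 and 1.3, and §7 lists what remains open. The Appendix proves a known lemma on equivariant maps.

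## 2. The main idea

We first map the complex generically to a space of slightly smaller dimension. We then use the remaining coordinates to separate points inside the finite fibres.

**Forbidden sets.** We need a little more generality than complexes. Let $K$ be a compact metric space with a closed, permutation invariant set $\mathcal F\subset K^r$, each member of which has $r$ distinct entries. The corresponding $r$-element subsets of $K$ are called *forbidden*. A map defined on $K$ is an *almost $r$-embedding* if it is constant on no forbidden set.

In a complex, the forbidden sets are the sets of $r$ points lying in pairwise disjoint faces. Equivalently, the *carriers* of the points, that is, the smallest faces containing them, are pairwise disjoint.

**Lifts.** Let $f:K\to Y$ be a map to a metric space. Denote by $\ell(f)$ the least $l$ for which there is a map $g:K\to\mathbb R^l$ such that $(f,g):K\to Y\times\mathbb R^l$ is an almost $r$-embedding.

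**Notation.**

(a) $\Sigma_j$ is the symmetric group, and $W_j^l=\{(w_1,\dots,w_j)\in(\mathbb R^l)^j:\sum w_i=0\}$.

(b) For $j\ge r$ and $\varepsilon>0$, $\widetilde M_j(f,\varepsilon)$ is the set of all $(x_1,\dots,x_j)\in K^j$ such that

- $fx_1=\dots=fx_j$;
- the points are at pairwise distances at least $\varepsilon$; and
- some $r$ of them form a forbidden set.

This set is compact, and $\Sigma_j$ acts on it freely.

(c) $\beta_j(f)$ is the least $l\ge0$ such that for each $\varepsilon>0$ there is a $\Sigma_j$-equivariant map $\widetilde M_j(f,\varepsilon)\to W_j^l-\{0\}$.

Both $\ell(f)$ and $\beta_j(f)$ are $\infty$ if no such $l$ exists.

**Theorem 2.1.** *If every fibre of $f:K\to Y$ has at most $n$ points, where $n\ge r$, then*
$$\max_{r\le j\le n}\beta_j(f)\ \le\ \ell(f)\ \le\ \beta_r(f)+\beta_{r+1}(f)+\dots+\beta_n(f).$$

**The beta-invariants.** For $r=j=2$ the number $\beta_j$ is the classical double point obstruction to lifting a map to an embedding; see [Me17]. Configurations of more than $r$ points, only some of which lie in disjoint faces, were used in [FS20] for the opposite purpose of finding intersections.

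**Sketch of the proofs.** We remove the $n$-fold points first, then the $(n-1)$-fold points, and so on. If $j$ is not a prime power, step $j$ costs two coordinates, however large the set of $j$-fold points is.

So only the prime powers $j\ge r$ are dangerous. For Theorem 1.3 a count of vertices shows that each of them costs one coordinate. For Theorem 1.2 only $j=q$ occurs, on a set of small dimension, and we treat it by obstruction theory.

## 3. The beta-invariants

**Idea of the invariants.** To lift a plane curve to a knot one chooses the upper branch at each double point. This is a section of the double covering of the double point set. At a triple point the three choices may be cyclically ordered, and then no height function realizes them. For the *largest* fibres no such conflict occurs, because each point belongs to at most one of them.

**Construction.** Put $M_j=\widetilde M_j(f,\varepsilon)/\Sigma_j$. The covering $\widetilde M_j\to M_j$ defines a vector bundle $\lambda_j$ with fibre $W_j^1$. An equivariant map $\widetilde M_j\to W_j^l-\{0\}$ is the same as a nowhere zero section of $l\lambda_j$. For $j=2$ these are the analogues of the double point data and the bundles $l\lambda$ of [CRS12, §3].

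**Proposition 3.1.** *We have $\beta_j(f)\le\ell(f)$ for each $j\ge r$.*

*Proof.* Let $(f,g)$ be an almost $r$-embedding. For $x\in\widetilde M_j(f,\varepsilon)$ the values $gx_1,\dots,gx_j$ are not all equal. Subtracting their mean gives the required map. ∎

In [HK98, CRS12] the classifying map of the covering is made highly connected by surgery. We do not need surgery, because we can solve our problem over the classifying space and pull the solution back.

**Proposition 3.2.** *If $j$ is not a prime power, then $\beta_j(f)\le2$ for every $f$.*

*Proof.* Cover the compact space $M_j$ by finitely many open sets over which the covering is trivial. A partition of unity gives an equivariant map from $\widetilde M_j$ to a finite join $\Sigma_j*\dots*\Sigma_j$. This join is a finite free $\Sigma_j$-complex, so it maps equivariantly to $W_j^2-\{0\}$ by Lemma A in the Appendix. ∎

**Definition of a generic map.** Let $K\subset\mathbb R^L$ be a complex. A map $f:K\to\mathbb R^m$ is *$n$-generic* if it is the restriction of a polynomial map and has the following property. For $2\le j\le n$ and any faces $\sigma_1,\dots,\sigma_j$, the tuples of distinct points with carriers $\sigma_1,\dots,\sigma_j$ and with a common image form a manifold of dimension
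$$\dim\sigma_1+\dots+\dim\sigma_j-(j-1)m .$$
In particular there are no such tuples if this number is negative.

**Proposition 3.3.** *For all $m\ge1$ and $n\ge2$ there is an $n$-generic map $K\to\mathbb R^m$.*

*Proof.* Let $P$ be the space of polynomial maps $\mathbb R^L\to\mathbb R^m$ of degree at most $n$. Let $C$ be the manifold of tuples of distinct points with the given carriers. Members of $P$ take arbitrary values at $j\le n$ distinct points. Hence the map
$$P\times C\to(\mathbb R^m)^{j-1},\qquad (f,x)\mapsto(fx_i-fx_j)_{i<j},$$
is a submersion. By parametric transversality, zero is a regular value on $f\times C$ for almost every $f$. There are only finitely many $C$ to consider. ∎

The next estimate holds also when $j$ is a prime power.

**Proposition 3.4.** *Let $K$ have at most $r(m+1)$ vertices, and let $f:K\to\mathbb R^m$ be $j$-generic. If $r$ does not divide $j$, then $\beta_j(f)\le1$.*

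*Proof.* For $x\in\widetilde M_j(f,\varepsilon)$ let $H(x)$ be the family of those $A\subset\{1,\dots,j\}$ for which $\{x_i:i\in A\}$ is forbidden. This family is nonempty. Write $1_A\in\mathbb R^j$ for the indicator vector of $A$, and $\mathbf 1=(1,\dots,1)$.

(1) *The convex hull of the vectors $1_A-\frac rj\mathbf 1\in W_j^1$, $A\in H(x)$, misses the origin.* Suppose that $\sum a_A1_A=\frac rj\mathbf 1$, where $a_A\ge0$ and $\sum a_A=1$. Let $\sigma_i$ be the carrier of $x_i$. For a vertex $v$ of $K$ put $I_v=\{i:v\in\sigma_i\}$. Each $A\in H(x)$ meets $I_v$ in at most one element, so
$$\tfrac rj|I_v|=\sum a_A|A\cap I_v|\le1 .$$
Since $r$ does not divide $j$, this gives $|I_v|\le (j-1)/r$. Summing over the vertices, we get
$$\sum_i(\dim\sigma_i+1)\le(m+1)(j-1).$$
Thus $\sum\dim\sigma_i\le(j-1)m-1$, which contradicts genericity.

(2) *Construction of the map.* By (1), for each $x$ there is $w\in W_j^1$ with $\langle w,1_A\rangle>0$ for all $A\in H(x)$. Carriers can only grow under a small displacement. So $H(x')\subset H(x)$ for $x'$ near $x$, and the same $w$ serves for $x'$.

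A partition of unity now gives a map $\varphi:\widetilde M_j(f,\varepsilon)\to W_j^1$ with $\langle\varphi(x),1_A\rangle>0$ for all $x$ and all $A\in H(x)$. Averaging over $\Sigma_j$ preserves this property and makes $\varphi$ equivariant. Since $H(x)\ne\emptyset$, the map $\varphi$ has no zeros. ∎

## 4. Completeness of the beta-invariants

In this section we prove Theorem 2.1. The step from multiplicity $j$ to multiplicity $j-1$ is the following lemma. It uses two scales because distinct points of a fibre may merge as the fibre varies.

**Splitting Lemma 4.1.** *Let $F:K\to Y$ be a map, $j\ge r$ and $0<2\delta<\varepsilon$. Assume that*

(i) *$\widetilde M_{j+1}(F,\delta)=\emptyset$; and*

(ii) *there is an equivariant map $\varphi:\widetilde M_j(F,\varepsilon)\to W_j^l$ such that $\langle\varphi(x),\varphi(x')\rangle>0$ whenever $\operatorname{dist}(x_i,x_i')<\delta$ for all $i$.*

*Then there is a map $g:K\to\mathbb R^l$ with $\widetilde M_j((F,g),\varepsilon)=\emptyset$.*

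*Proof of Theorem 2.1 modulo Lemma 4.1.* The left inequality is Proposition 3.1. For the right one we may assume that all the numbers $l_j=\beta_j(f)$ are finite.

(1) *Choice of the scales.* By compactness there is $\varepsilon_r>0$ such that the points of each forbidden set are at pairwise distances at least $\varepsilon_r$. For $j=r,\dots,n$ in turn, take an equivariant map $\varphi_j$ from $\widetilde M_j(f,\varepsilon_j)$ to the unit sphere of $W_j^{l_j}$. By uniform continuity choose $0<\varepsilon_{j+1}<\varepsilon_j/2$ so that $\varphi_j$ satisfies the inequality in (ii) with $\delta=\varepsilon_{j+1}$.

(2) *Descent.* For $j=n,n-1,\dots,r-1$ we construct a map $F_j=(f,g_n,\dots,g_{j+1})$ with $\widetilde M_{j+1}(F_j,\varepsilon_{j+1})=\emptyset$. The map $F_n=f$ has this property by assumption.

Suppose that $F_j$ is constructed and $j\ge r$. Since $\widetilde M_j(F_j,\varepsilon_j)\subset\widetilde M_j(f,\varepsilon_j)$, the lemma applies to $F_j$ and the restriction of $\varphi_j$. It gives $g_j:K\to\mathbb R^{l_j}$, and we put $F_{j-1}=(F_j,g_j)$.

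At the end $\widetilde M_r(F_{r-1},\varepsilon_r)=\emptyset$. By the choice of $\varepsilon_r$, the map $F_{r-1}$ is an almost $r$-embedding. ∎

*Proof of Lemma 4.1.* Put $Z=\widetilde M_j(F,\varepsilon)$ and define $p:Z\to Y$ by $p(x)=Fx_1$. Write $\varphi=(\varphi^1,\dots,\varphi^j)$. For a map $g:K\to\mathbb R^l$ put
$$P_g(x)=\sum_{i=1}^j\langle gx_i,\varphi^i(x)\rangle,\qquad x\in Z .$$
This function is continuous and $\Sigma_j$-invariant. It vanishes at $x$ if $gx_1=\dots=gx_j$, because $\sum\varphi^i=0$. So it suffices to find $g$ with $P_g>0$ on $Z$.

(1) *One fibre.* Take $y\in pZ$ and $x\in p^{-1}y$. Every point $z\in F^{-1}y$ is at distance less than $\delta$ from some $x_i$, since otherwise $(x_1,\dots,x_j,z)\in\widetilde M_{j+1}(F,\delta)$.

Let $x'\in p^{-1}y$. As $2\delta<\varepsilon$, two entries of $x'$ cannot be that close to the same $x_i$. So after permuting $x'$ we have $\operatorname{dist}(x_i,x'_i)<\delta$ for all $i$.

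The closed $\delta$-balls about the points $x_i$ are disjoint. Take a map $g_y:K\to\mathbb R^l$ equal to $\varphi^i(x)$ on the $i$-th ball. Then $P_{g_y}(x')=\langle\varphi(x),\varphi(x')\rangle>0$. Thus $P_{g_y}>0$ on $p^{-1}y$.

(2) *Gluing.* The set $U_y=Y-p\{x\in Z:P_{g_y}(x)\le0\}$ is an open neighbourhood of $y$. Cover the compact set $pZ$ by finitely many sets $U_{y_a}$. Take functions $\rho_a\ge0$ on $Y$, supported in $U_{y_a}$, whose sum is $1$ on $pZ$. For $g=\sum_a(\rho_a\circ F)g_{y_a}$ we have
$$P_g(x)=\sum_a\rho_a(px)P_{g_{y_a}}(x)>0 \quad\text{for all } x\in Z. \qquad∎$$

## 5. Lifting without loss of dimension

In this section $r$ is not a prime power and $q$ is the least prime power exceeding $r$. There is a power of $2$ between $r$ and $2r-2$, so $q\le2r-2$. Put
$$e=2r,\qquad c=(q-1)e-(q-r+1).$$

By Theorem 2.1 and Proposition 3.2,
$$\ell(f)\le2(q-r)\le e\quad\text{if all fibres of $f$ have fewer than $q$ points.}\tag{$*$}$$
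We now show that the same $e$ coordinates suffice when $q$-fold points are present in small dimension.

**Theorem 5.1.** *Let $K$ be a complex and $f:K\to\mathbb R^m$ the restriction of a polynomial map. Assume that all fibres have at most $q$ points, and that the set of points with exactly $q$ preimages has dimension at most $c$. Then $\ell(f)\le e$.*

We compare colourings of a fibre with coherent families of colourings of its subsets of size less than $q$. This device is borrowed from embedding calculus [GW99], but no results of that theory are needed.

**Definition of the spaces $X(V)$ and $T(V)$.** Let $V$ be a finite set with a family of $r$-element subsets called *edges*. A *colouring* is a map $V\to\mathbb R^e$. For $A\subset V$ let $U_A$ be the space of colourings that are constant on no edge contained in $A$. Put $X(V)=U_V$.

Let $B(V)\subset[0,1]^V$ consist of the functions with at most $q-1$ nonzero values. Let $T(V)$ be the space of all maps $\gamma:B(V)\to(\mathbb R^e)^V$ such that $\gamma(u)\in U_{u^{-1}(1)}$ for each $u$. The constant maps give an inclusion $X(V)\subset T(V)$.

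For a map $\alpha$ from $V$ to another set, let $\alpha_*u$ be the function $z\mapsto\max\{u(v):\alpha v=z\}$, where $\max\emptyset=0$. Suppose that $\alpha:V\to V'$ takes each edge onto an edge. Then the formula
$$(\alpha^*\gamma)(u)=\gamma(\alpha_*u)\circ\alpha$$
defines a map of pairs $\alpha^*:(T(V'),X(V'))\to(T(V),X(V))$. This construction is functorial.

**Connectivity Lemma 5.2.** *The inclusion $X(V)\subset T(V)$ is a homotopy equivalence if $|V|<q$, and is $c$-connected if $|V|=q$.*

*Proof of Theorem 5.1 modulo Lemma 5.2.* The proof has four steps.

(1) *Sheets.* We use Hardt's triviality theorem and the semialgebraic triangulation theorem [BCR98, Theorems 9.3.2 and 9.2.1]. They give a finite triangulation of $fK$ such that $f$ is a trivial finite covering over each open simplex, with each sheet contained in one open face of $K$.

Let $\tau$ be a closed simplex of this triangulation. The section over $\operatorname{Int}\tau$ given by a sheet extends continuously to $\tau$. Indeed, its cluster set at a boundary point is a nested intersection of compact connected sets and lies in a finite fibre, so it is a single point.

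Let $V_\tau$ be the set of all continuous sections $v:\tau\to K$ of $f$. For $y\in\operatorname{Int}\tau$, evaluation at $y$ is a bijection $V_\tau\to f^{-1}y$. Call a subset of $V_\tau$ an edge if its image under this bijection is forbidden. This does not depend on $y$.

Since $\mathcal F$ is closed, an edge evaluates to a forbidden set at every point of $\tau$. Hence for a face $\tau'\subset\tau$ the restriction map $\alpha:V_\tau\to V_{\tau'}$ takes edges onto edges.

(2) *Reformulation.* Call a family of maps $s_\tau:\tau\to T(V_\tau)$ *compatible* if $s_\tau|_{\tau'}=\alpha^*\circ s_{\tau'}$ whenever $\tau'\subset\tau$. It suffices to find a compatible family with values in the spaces $X(V_\tau)$.

Given such a family, put $g(v(y))=s_\tau(y)(v)$. By compatibility $g:K\to\mathbb R^e$ is well defined. It is continuous on each of the finitely many compact sets $v(\tau)$, which cover $K$. It is nonconstant on each forbidden set contained in a fibre of $f$. So $(f,g)$ is an almost $r$-embedding.

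(3) *A compatible family in the spaces $T(V_\tau)$.* Let $R$ be the set of functions $u:K\to[0,1]$ with at most $q-1$ nonzero values. Give it the Hausdorff distance between the compact sets $\{(x,t):0\le t\le u(x)\}\subset K\times[0,1]$. Then $R$ is a continuous image of $(K\times[0,1])^{q-1}$, so it is compact. Consider the compact space
$$\widehat K=\{(u,x)\in R\times K:u(x)=1\}.$$
Call $r$ points of $\widehat K$ forbidden if their second coordinates form a forbidden set in $K$.

The fibres of the projection $\widehat K\to R$ have fewer than $q$ points. By $(*)$ there is a map $\Phi:\widehat K\to\mathbb R^e$ that is nonconstant on each forbidden set contained in a fibre. Extend $\Phi$ to $R\times K$ by the Tietze theorem.

For $y\in\tau$ let $\operatorname{ev}_y:V_\tau\to K$ be the evaluation map. Put
$$t_\tau(y)(u)(v)=\Phi\bigl((\operatorname{ev}_y)_*u,\ v(y)\bigr),\qquad u\in B(V_\tau),\ v\in V_\tau .$$
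This is continuous in $(y,u)$. If $u=1$ on an edge, then the corresponding $r$ arguments of $\Phi$ form a forbidden set in one fibre of $\widehat K\to R$. So $t_\tau$ takes values in $T(V_\tau)$. Compatibility is immediate from the formula.

(4) *Compression.* If $|V_\tau|=q$, then $\dim\tau\le c$. So by Lemma 5.2 the pair $(T(V_\tau),X(V_\tau))$ is $(\dim\tau)$-connected for every $\tau$.

By induction on $\dim\tau$ we construct compatible homotopies from the maps $t_\tau$ to maps into $X(V_\tau)$. The homotopies for the proper faces of $\tau$ define a homotopy of $t_\tau|_{\partial\tau}$ that ends in $X(V_\tau)$. By the connectivity of the pair, it extends to a homotopy of $t_\tau$ that ends in $X(V_\tau)$. The final maps form the family required in (2). ∎

*Proof of Lemma 5.2.* In the standard triangulation of the cube, $B(V)$ is the order complex of the subsets $A\subset V$ with $|A|<q$. A map $\gamma$ belongs to $T(V)$ exactly when it takes each simplex $A_0\subset\dots\subset A_t$ into $U_{A_0}$. Therefore
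$$T(V)=\operatorname*{holim}_{|A|<q}U_A .$$
If $|V|<q$, the diagram has the initial term $U_V$, and the assertion follows.

Let $|V|=q$. Then the homotopy fibre of $X(V)\to T(V)$ is the total homotopy fibre of the $q$-cube $(U_A)$. We take an injective colouring as the base point. Put $L_A=(\mathbb R^e)^V-U_A$. This is a finite union of linear subspaces of codimension $(r-1)e$, and is empty for $|A|<r$. So each $U_A$ is $((r-1)e-2)$-connected.

Since $\dim B(V)=q-1\le(r-1)e-2$, the space $T(V)$ is connected. It remains to show that the total fibre is $(c-1)$-connected.

(1) *Passage to homology.* By the Freudenthal theorem each map $U_A\to\Omega^\infty\Sigma^\infty U_A$ is $(2(r-1)e-3)$-connected. So the induced map of total fibres is $(2(r-1)e-3-q)$-connected. This number is at least $c$, because
$$2(r-1)e-3-q-c=(2r-1-q)e-r-2\ge r-2 .$$
Let $\mathbf F$ be the total fibre of the cube of spectra $(\Sigma^\infty U_A)$. By the Hurewicz theorem it suffices to prove that $H_i(\mathbf F)=0$ for $i<c$.

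(2) *Duality.* By Alexander duality $\widetilde H_i(U_A)\cong H_c^{qe-1-i}(L_A)$, naturally with respect to the maps of the cube. Thus $H_i(\mathbf F)$ is the cohomology in degree $qe-1-i$ of the total complex of
$$C_c^*(L_V)\to\bigoplus_{|A|=q-1}C_c^*(L_A)\to\dots\to\bigoplus_{|A|=r}C_c^*(L_A).$$
Here $C_c^*$ denotes cochains with compact support, and the columns are numbered $0,\dots,q-r$.

(3) *Stratification.* Stratify the colourings by the partition of $V$ into colour classes. For each stratum $S$, the intersection $L_A\cap S$ is either $S$ or empty. By the exact sequences for compact supports, it suffices to bound the cohomology of the complex above with $L_A$ replaced by $L_A\cap S$.

Suppose that $S$ has at least two colour classes. Since $q<2r$, one of them has fewer than $r$ elements. An element $v$ of this class lies in no monochromatic edge. So $L_A\cap S=L_{A\cup\{v\}}\cap S$ for all $A$, and the total complex is acyclic.

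The remaining stratum is the diagonal $\mathbb R^e$. It contributes only in degrees at most $e+q-r$. Hence $H_i(\mathbf F)\ne0$ implies $qe-1-i\le e+q-r$, that is, $i\ge c$. ∎

## 6. The van Kampen–Flores criterion and the Tverberg bound

*Proof of Theorem 1.2.* (1) *Necessity.* Let $(q-1)d\le qk+q-r$, and let $K$ be the $k$-skeleton of $\Delta^{(q-1)(d+2)}$. Any map $K\to\mathbb R^d$ extends to the simplex. Theorem 1.1(b) with $s=q-r$ gives $r$ pairwise disjoint faces of $K$ whose images have a common point.

(2) *Sufficiency for $r=q$.* Here $(r-1)d>rk$, so an $r$-generic map has no $r$-fold points.

(3) *Sufficiency for $r<q$.* Put $m=d-e$, where $e=2r$, and take a $(q+1)$-generic map $f:K\to\mathbb R^m$. Since $k\ge2rq^2$, we have
$$m-k>\frac k{q-1}-2r\ge\frac kq .$$
Thus $(q+1)k<qm$, and all fibres of $f$ have at most $q$ points. The set of points with $q$ preimages has dimension at most
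$$qk-(q-1)m=(q-1)e-\bigl((q-1)d-qk\bigr)\le c .$$
By Theorem 5.1, $f$ lifts to an almost $r$-embedding in $\mathbb R^{m+e}=\mathbb R^d$. ∎

Theorem 1.3 follows from a more precise statement.

**Theorem 6.1.** *Let $r$ not be a prime power, $n\ge r$ and $k\ge0$. Then $\Delta^{r(k+2)-2}$ has an almost $r$-embedding in $\mathbb R^d$ for*
$$d\ge k+\lfloor k/n\rfloor+n+\lfloor n/r\rfloor-r+3 .$$

The lower bound for $N_6(1000)$ in §1 is the case $n=29$, $k=938$.

*Proof of Theorem 1.3 modulo Theorem 6.1.* For $d\le9$ the lower bound is trivial. For $d>9$ put $k=\lfloor d-3\sqrt d\rfloor$ and $n=\max\{r,\lceil\sqrt d\rceil\}$. Then $k/n\le\sqrt d$.

The number $n+\lfloor n/r\rfloor-r+3$ equals $4$ if $n=r$. Otherwise it is at most $\frac76(\sqrt d+1)-3$, because $r\ge6$. In both cases it is at most $2\sqrt d$. So Theorem 6.1 applies and gives
$$N_r(d)\ge r(k+2)-1\ge r(d-3\sqrt d).$$

Now let $r+1$ be a prime power. Extend a given map of $\Delta^{r(d+1)-1}$ to a simplex with one more vertex, and apply Theorem 1.1(a) with $q=r+1$. At least $r$ of the resulting faces avoid the new vertex. Hence $N_r(d)\le r(d+1)-1$, and the limit follows. ∎

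*Proof of Theorem 6.1.* (1) *The skeleton.* Let $K$ be the $k$-skeleton of $\Delta^{r(k+2)-2}$, and put $m=k+\lfloor k/n\rfloor+1$. Take an $(n+1)$-generic map $f:K\to\mathbb R^m$. Since $(n+1)k<nm$, its fibres have at most $n$ points.

Let $r\le j\le n$. If $r$ divides $j$, then $j$ is not a prime power, and $\beta_j(f)\le2$ by Proposition 3.2. Otherwise $\beta_j(f)\le1$ by Proposition 3.4, because $K$ has $r(k+2)-1\le r(m+1)$ vertices. By Theorem 2.1,
$$\ell(f)\le n-r+1+\lfloor n/r\rfloor .$$
So there is an almost $r$-embedding $F:K\to\mathbb R^{d-1}$.

(2) *The simplex.* This step is the constraint method of [Gr10, BFZ14]. Extend $F$ to the simplex and add the coordinate $\operatorname{dist}(\cdot,K)$. Suppose that $r$ points from pairwise disjoint faces have the same image. One of the faces has at most $k+1$ vertices, so the last coordinate of this image is zero. Hence all $r$ points lie in $K$, contrary to the choice of $F$. ∎

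## 7. Concluding remarks

The next example shows that the bound on the number of vertices in Proposition 3.4 cannot be dropped. It also shows that $\beta_r$ alone does not control $\ell$.

**Example.** *For $r=6$ there are $8$-generic maps $f$ with $\beta_6(f)\le2$ and with $\beta_7(f)$ arbitrarily large.*

*Proof.* Let $K$ be the $k$-skeleton of $\Delta^{7k+12}$. Take an $8$-generic map $f:K\to\mathbb R^m$ with $m=k+\lfloor k/7\rfloor+1$. Its fibres have at most $7$ points. By Theorem 1.1(b) we have $m+\ell(f)>7k/6$. So Theorem 2.1 and Proposition 3.2 give $\beta_7(f)\ge\ell(f)-2>k/42-3$. ∎

**Further investigation.** Our results leave the following questions open.

(i) *Small dimensions.* Does Theorem 1.2 hold without the assumption $k\ge2rq^2$?

(ii) *The error term.* Is $6d-N_6(d)$ bounded from above? The term $\sqrt d$ in Theorem 1.3 arises because we spend new coordinates on each multiplicity.

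(iii) *Longer gaps between prime powers.* Is $\lim N_r(d)/d=r$ also when neither $r$ nor $r+1$ is a prime power? The first case is $r=14$. By Theorem 1.3, only the upper bound announced in [FS20] is needed.

## Appendix. Equivariant maps to a sphere

The following strengthening of Özaydin's theorem is proved in [AKS23]; compare [Ba93]. We include the argument for completeness.

**Lemma A.** *If $j\ge2$ is not a prime power, then every finite free $\Sigma_j$-CW complex has an equivariant map to the unit sphere $S$ of $W_j^2$.*

*Proof.* Identify $W_j^2$ with $\{w\in\mathbb C^j:\sum w_i=0\}$. The action is complex linear, so it preserves the orientation of $S$.

(1) *Arithmetic.* Let $p$ be a prime, and write $j=p^ab$ with $p\nmid b$. Then $b>1$ and $\binom j{p^a}\equiv b\pmod p$. So the numbers $\binom jt$, $0<t<j$, have no common prime divisor. Choose integers $a_t$ with $1+\sum a_t\binom jt=0$.

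(2) *An equivariant map $h:S\to S$ of degree zero.* The points of $S$ with stabilizer $\Sigma_t\times\Sigma_{j-t}$ form a circle. For each $t$ choose $|a_t|$ points on this circle, with all chosen points lying in distinct orbits. Deform the identity equivariantly so that it collapses disjoint round balls of a small radius $\rho$, centred at the points of these orbits, to their centres.

Redefine the map on the ball about a chosen point $z$ as follows. Send the point at distance $u\rho$ from $z$ in the unit tangent direction $v$ to
$$-\cos(\pi u)\,z+\sin(\pi u)\,v,\qquad 0\le u\le1 .$$
This map takes the boundary to $z$, commutes with the stabilizer of $z$, and covers $S$ with degree $\pm1$.

The reflection in the real hyperplane orthogonal to $iz$ fixes $z$ and commutes with its stabilizer. Composing with it if necessary, we make the degree equal to the sign of $a_t$. Extend equivariantly to the $\binom jt$ balls of the orbit. The resulting map $h$ has degree $1+\sum a_t\binom jt=0$, so it is nonequivariantly null-homotopic.

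(3) *Extension over skeleta.* An equivariant map to $S$ exists on the vertices. Let $\psi$ be an equivariant map on the $s$-skeleton. Then $h\circ\psi$ is null-homotopic on the boundary of each $(s+1)$-cell. Extend it over one cell in each orbit, and then equivariantly. After finitely many steps we obtain the required map. ∎
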